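# A Complexity Dichotomy for Real-Valued Holant\* Problems on Every Finite Domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Holant problems in which all unary functions are available, we ask which constraint functions admit a polynomial-time algorithm. An instance of $\mathrm{Holant}^*(\mathcal F)$ is a graph whose vertices carry unary functions or functions from $\mathcal F$. The task is to sum the product of these functions over all assignments of domain values to the edges. The classifications known to us concern domains of size at most four, and beyond the Boolean domain they require symmetric functions.

We prove that, for every finite domain and every finite set $\mathcal F$ of real algebraic functions, the problem is solvable in polynomial time or #P-hard. The same holds for complex-valued sets that are closed under conjugation. The dichotomy is effective, and the tractable functions are built from direct sums and traces of matrix products.

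## 1 Introduction

Dichotomy theorems now cover large parts of exact counting. They are known for graph homomorphisms [6, 14] and for counting constraint satisfaction problems on all finite domains [4, 7, 15], and Liu and Meng [20] recently made the complex-weighted classification effective. These frameworks allow a variable to be read arbitrarily often. Holant problems, introduced by Cai, Lu, and Xia [9] following Valiant's holographic algorithms [24], drop this assumption. They include counting matchings, counting edge colorings, and contracting tensor networks.

A *signature* of arity $n$ on the domain $[q]$ is a function from $[q]^n$ to the algebraic complex numbers. A *network* is a multigraph in which every vertex $v$ carries a signature $T_v$, whose arguments are the edges at $v$ in a given order. Its *value* is

$$\sum_{x\colon E\to[q]}\ \prod_v T_v(x|_{E(v)}).$$

The problem $\mathrm{Holant}^*(\mathcal F)$ asks for the value of a network whose signatures are members of $\mathcal F$ or rational unary functions given in the input.

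For $q=2$, this problem was classified by Cai, Lu, and Xia [10], and Shao and Cai [22] handled real signatures even without unary functions. Much less is known for larger domains. Cai, Lu, and Xia [11] classified a single symmetric ternary signature for $q=3$. Liu, Fan, and Cai [21] did so for $\{0,1\}$-valued symmetric ternary signatures and $q=4$. The strongest result that we know for sets of signatures is the following.

**Theorem 1.1** (Cai and Ihm [8]). *For every set $\mathcal F$ of real symmetric signatures on a domain of size three, $\mathrm{Holant}^*(\mathcal F)$ is solvable in polynomial time or #P-hard.*

We remove the restrictions on the domain and on symmetry.

**Theorem 1.2.** *Let $\mathcal F$ be a finite set of signatures on any finite domain. If $\mathcal F$ is closed under complex conjugation, in particular if it is real, then $\mathrm{Holant}^*(\mathcal F)$ is solvable in polynomial time or #P-hard.*

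Our reductions need only finitely many algebraic unary functions, and our algorithm accepts unary functions over any fixed number field. Hence the theorem does not depend on the convention chosen for them.

Larger domains bring new tractable cases. For example, the trilinear form $\operatorname{tr}(XYZ)$ on $k\times k$ matrices is a tractable signature with $q=k^2$. We describe all tractable sets by finite objects called *layouts* (Definition 4.3).

**Theorem 1.3.** *There is an algorithm that, given $\mathcal F$ as in Theorem 1.2, returns a correct verdict, either "polynomial time" or "#P-hard". Unless $\mathrm{FP}=\#\mathrm P$, the tractable sets are exactly those that have a layout.*

For one symmetric signature, the criterion takes a closed form.

**Theorem 1.4.** *Let $T$ be a real symmetric signature of arity $n\ge3$ on $[q]$. If $T=\sum_\alpha v_\alpha^{\otimes n}$ for vectors $v_\alpha\in\mathbb C^q$ that are pairwise orthogonal under the Hermitian product, then $\mathrm{Holant}^*(\{T\})$ is solvable in polynomial time. Otherwise, it is #P-hard.*

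Our proofs use adjoints throughout. They do not classify complex sets that are not closed under conjugation, so they do not subsume [10, 11]. They also do not cover Holant problems without unary functions.

## 2 Technical Overview

Our hardness proof resembles in outline the method that Focke, Marx, Mc Inerney, Neuen, Sankar, Schepper, and Wellnitz [16] use for counting generalized dominating sets. They first prove hardness for a problem with additional relations on the states of vertices. They then remove these relations by attaching many copies of a gadget and interpolating. Interpolation supplies effects that no gadget has, such as forcing the state of a vertex or using negative weights.

### 2.1 Lower Bound for the Problem with Switches

In [16], each vertex comes with a state: it is selected or not. A Holant problem has no distinguished states, since its value is invariant under orthogonal changes of basis. Our additional relation must therefore supply the states as well.

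We call it a *switch*. A switch decomposes a subspace into blocks and forces two edges to lie in the same block. With a switch, blocks can be copied like the values of an ordinary variable. The problem is then hard unless all interactions between switches have blocks of rank one, as for partition functions [5, 6].

### 2.2 Realizing Switches

**From gadgets to algebras.** Interpolation on the eigenvalues of a gadget yields inverses and projectors (compare [12, 14]). With these, we realize the algebra of operators that some edges of a gadget induce on another edge. A non-trivial center of this algebra is a switch.

**Failure yields structure.** The main work is the case in which there is no switch. We show that the algebras induced by disjoint sets of edges commute. Consequently, each edge splits into *wires*, and the wires are connected only in pairs. Such a network is a union of paths and cycles.

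**Related techniques.** Lemma 8.1 is the operator-algebra form [2] of the Knill–Laflamme condition [19]. Decomposing a space by commuting algebras is familiar from Bravyi and Vyalyi [3]. Lemma 5.3 uses the two classes of three-qubit states [13] and a triangle gadget, as in the work of Backens [1]. The propagation of labels in our algorithm resembles the use of arc consistency by Göbel et al. [18].

### 2.3 Organization of this Article

Section 3 fixes notation. Section 4 derives the main theorems from four lemmas, which the remaining sections prove. Section 5 constructs switches, and Section 6 gives the lower bound. Sections 7 and 8 analyze tensors with and without a switch. Section 9 constructs layouts and gives the algorithm.

## 3 Preliminaries

### 3.1 Basics

**Tensors and operators.** Let $\mathbb K$ be the field of algebraic complex numbers, and let $V=\mathbb K^q$. All linear algebra is over $\mathbb K$. Orthogonality refers to $\langle x,y\rangle=x^\dagger y$, whereas contraction along an edge uses $x^{\mathsf T}y$.

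A signature is a tensor in $V^{\otimes n}$, and its positions are its *legs*. We also view it as a multilinear form or, after dividing the legs into inputs and outputs, as a linear map. A *slice* arises by contracting legs with vectors. The *support* of a leg is the span of the vectors obtained by contracting all other legs.

A non-zero tensor is *irreducible* if it is not a tensor product over two non-empty sets of legs. The polynomial factors of a multilinear form are multilinear forms on disjoint sets of legs. Hence the factorization into irreducible tensors is unique up to scalars.

An operator on a subspace $L$ is extended by zero on $L^\perp$, and $I_L$ is the orthogonal projector onto $L$. For $L\subseteq V$, the space $\operatorname{End}(L)$ is thus a subspace of $V\otimes V$, and a linear map on it is a tensor of arity four. We write $X^+$ for the Moore–Penrose inverse.

**Standard facts.**

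- **(F1)** In a linear space of matrices of rank at most one, the non-zero members share their column space or share their row space.
- **(F2)** A Laurent polynomial in $z$ and $\bar z$ that vanishes on $(\mathbb K^*)^r$ is zero. Thus an identity in $z,\bar z$ remains true when $\bar z$ is replaced by an independent $\bar z'$ (*polarization*). Moreover, if every $z$ satisfies one of finitely many systems of such equations, then one system holds for all $z$.
- **(F3)** A unital $*$-algebra $\mathcal A\subseteq\operatorname{End}(L)$ has the form $\bigoplus_\alpha\operatorname{End}(A_\alpha)\otimes I$ for an orthogonal decomposition $L=\bigoplus_\alpha A_\alpha\otimes B_\alpha$. Its commutant is $\mathcal A'=\bigoplus_\alpha I\otimes\operatorname{End}(B_\alpha)$. It is a *factor* if there is one summand. Commuting factors act on different tensor factors of $L$.

**Lemma 3.1.** *If $T$ is irreducible of arity at least three, then contracting any chosen leg with a generic vector leaves an irreducible tensor.*

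*Proof.* Divide the other legs into two non-empty sets, and view the slices as matrices. If all had rank at most one, then $T$ would be reducible by (F1). So a generic slice has rank at least two for each of the finitely many divisions. ∎

### 3.2 Realizable Tensors

From now on, $\mathcal F$ is finite and closed under conjugation.

**Definition 3.2.** The *realizable* tensors form the smallest class that contains $\mathcal F$, all vectors, and the identity matrix, and is closed under two rules.

1. *Gadgets:* take tensor products, permute legs, and contract pairs of legs.
2. *Spectral rule:* let $X=\sum_i\lambda_i\Pi_i$ be positive semidefinite, with distinct positive eigenvalues $\lambda_i$. Form $f(X)=\sum_i f(\lambda_i)\Pi_i$, where $f$ is the indicator of the largest eigenvalue or a homomorphism from the multiplicative group generated by the $\lambda_i$ to $\mathbb K^*$.

A subspace of $V^{\otimes n}$ is realizable if its orthogonal projector is. A *port* is a realizable subspace of $V$.

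**Lemma 3.3.** *If $\mathcal G$ is a finite set of realizable tensors, then $\mathrm{Holant}^*(\mathcal F\cup\mathcal G)$ reduces to $\mathrm{Holant}^*(\mathcal F)$ in polynomial time.*

*Proof.* We undo one derivation step at a time. Gadgets are simply substituted. If a fixed algebraic vector occurs $N$ times, the value is a polynomial of degree at most $N$ in its entries. We interpolate it on $\{0,\dots,N\}^q$.

Suppose that $f(X)$ occurs $N$ times, and replace every occurrence by $X^k$. The value becomes $\sum_\lambda c_\lambda\lambda^k$, where $\lambda$ ranges over the polynomially many distinct products of $N$ positive eigenvalues. The $c_\lambda$ do not depend on $k$, so a Vandermonde system recovers them. The desired value is $\sum_\lambda c_\lambda f(\lambda)$ if $f$ is a homomorphism, and the coefficient of the largest $\lambda$ otherwise. All computations take place in a fixed number field. ∎

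**Lemma 3.4.**

1. *Scalar multiples, conjugates, adjoints, Moore–Penrose inverses, and irreducible factors of realizable tensors are realizable.*
2. *Images and supports of realizable tensors are realizable. So are non-zero intersections of realizable subspaces.*
3. *Let $X$ be realizable and positive definite on a port $L$. There is a family $X(z)$, given by Laurent polynomials in $z\in(\mathbb K^*)^r$, of realizable invertible operators on $L$. Its members are combinations of the eigenprojectors of $X$, and it contains $X^s$ for every rational $s$.*

*Proof.* Both rules are compatible with conjugation, and transposition permutes legs. Scalars and factors are obtained by contracting with vectors. We have $X^+=(X^\dagger X)^+X^\dagger$, so $f(\lambda)=1/\lambda$ gives inverses.

The choice $f=1$ for $XX^\dagger$ gives the image of $X$. A non-zero intersection $L\cap L'$ is the top eigenspace of $I_LI_{L'}I_L$.

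Finally, the eigenvalues of $X$ on $L$ generate a free abelian group. Let $X(z)=f(X)$, where $f$ maps a fixed basis of this group to $z_1,\dots,z_r$. ∎

## 4 High-level Constructions and Proofs of Main Theorems

### 4.1 Switches and Layouts

**Definition 4.1** (Switch). A *switch* on a port $L$ is a family $(P_\alpha)_{\alpha\in\Lambda}$ of at least two non-zero idempotents on $L$ such that

- $P_\alpha P_\beta=0$ for $\alpha\ne\beta$ and $\sum_\alpha P_\alpha=I_L$, and
- $\sum_\alpha P_\alpha\otimes P_\alpha$ is realizable.

The indices are *labels*, and the images are *blocks*.

**Definition 4.2** (Tame and wild). A matrix $K$ is a *coupling* of the switches $P$ and $P'$ if $\sum_{\alpha,\beta}K_{\alpha\beta}P_\alpha\otimes P'_\beta$ is realizable. Its *pattern* is the relation $\{(\alpha,\beta)\mid K_{\alpha\beta}\neq0\}$. The set $\mathcal F$ is *wild* if some coupling has an invertible $2\times2$ submatrix with at most one zero entry. Otherwise, it is *tame*.

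A relation is *rectangular* if it is a union of products $\Lambda_i\times\Lambda_i'$, its *components*, where the $\Lambda_i$ are disjoint and the $\Lambda'_i$ are disjoint. A *rectangular system* on some finite sets is a family of rectangular relations between them. It must contain the identity relation of every subset and be closed under composition and converse.

**Definition 4.3** (Layout). A *layout* of $\mathcal F$ consists of a finite set $\mathcal B$ of matrices, closed under transposition, and a finite set of irreducible tensors of arity at least three, called *nodes*. A tensor is *covered* if it is a tensor product of nodes, members of $\mathcal B$, vectors, and scalars. All members of $\mathcal F$ are covered, and each node has one of two types.

- A *switching node* is written as $T=\sum_{\alpha\in\Lambda_T}T_\alpha$ with at least two terms, all non-zero. On each leg, the supports of the $T_\alpha$, called blocks, are linearly independent. Every proper partial sum is covered.
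- In a *wired node*, the support of each leg is identified with a tensor product of one or two spaces, called *wires*. The node is then a product of tensors with at most two wires each.

The layout also specifies a rectangular system on the sets $\Lambda_T$. A *link* is a possibly empty product $E$ of matrices from $\mathcal B$, viewed as the form $x^{\mathsf T}Ey$ on the supports of two legs of nodes. We require the following of every link.

- **(L1)** Between two wired legs, it is a product of tensors with at most two wires each.
- **(L2)** Between a switching leg and a wired leg, it has rank at most one or vanishes on all blocks but one.
- **(L3)** Between two switching legs, it vanishes on all pairs of blocks outside some relation $R$ of the system. On every component of $R$ with at least two labels on each side, it has rank at most one.

### 4.2 Proofs of the Main Theorems

We defer the proofs of the next four lemmas to Sections 6, 9.1, 9.2, and 8.3, respectively.

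**Lemma 4.4.** *If $\mathcal F$ is wild, then $\mathrm{Holant}^*(\mathcal F)$ is #P-hard.*

**Lemma 4.5.** *If $\mathcal F$ is tame, then it has a layout.*

**Lemma 4.6.** *If $\mathcal F$ has a layout, then $\mathrm{Holant}^*(\mathcal F)$ is solvable in polynomial time.*

**Lemma 4.7.** *If $\mathcal F$ is tame, then every realizable symmetric tensor of arity $n\ge3$ is a sum of $n$th tensor powers of pairwise orthogonal vectors.*

*Proof of Theorem 1.2.* Combine Lemmas 4.4, 4.5, and 4.6. ∎

*Proof of Theorem 1.3.* The characterization follows from the same three lemmas. For the algorithm, we run two searches in parallel, at least one of which succeeds.

The first enumerates realizable tensors and looks for a witness of wildness. The spectral rule is effective because a basis of the multiplicative relations among given algebraic numbers is computable [17].

The second enumerates candidate layouts. Only (L1)–(L3) involve infinitely many objects. Each asks whether explicit polynomials, of some degree at most $k$, vanish on all products $E$ of matrices from $\mathcal B$. Such a polynomial is a linear function of $\bigoplus_{i\le k}E^{\otimes i}$. We compute the span of these matrices by starting with $E=I$ and multiplying by the generators until the span stops growing. ∎

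*Proof of Theorem 1.4.* If $T$ does not have the stated form, then $\{T\}$ is wild by Lemma 4.7, and Lemma 4.4 applies.

Otherwise, discard zero vectors. The binary slices of $T$ span the same space as the matrices $v_\alpha v_\alpha^{\mathsf T}$. The only rank-one members of this space are multiples of these matrices. Since $T$ is real, each $\bar v_\alpha$ is therefore parallel to some $v_\beta$. Hence $v_\alpha^{\mathsf T}v_\beta\ne0$ for exactly one $\beta$.

Expand every copy of $T$ as a sum. In a connected network, the term chosen at one copy determines the terms at all other copies. So there are at most $q$ non-zero terms to add. ∎

## 5 Constructing Switches

We begin with the general source of switches.

**Lemma 5.1.** *Let $L$ be a port. Let $\mathcal N\subseteq\operatorname{End}(L)$ be a realizable subspace that contains $I_L$ and is closed under adjoints. The algebra $\mathcal A$ generated by $\mathcal N$ and its commutant are realizable. If $\mathcal A$ is not a factor, then $L$ carries a switch.*

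*Proof.* Matrix multiplication is a gadget. Hence the span of all products of $k$ elements of $\mathcal N$ is the image of a realizable map. For $k\ge(\dim L)^2$, this span is $\mathcal A$.

The projector onto $\mathcal A$ is the tensor $\sum_a a\otimes\bar a$, where $a$ ranges over an orthonormal basis. Regrouping its legs gives the map $X\mapsto\sum_a aXa^\dagger$. By (F3), the image of this map is $\mathcal A'$.

Thus the center $\mathcal A\cap\mathcal A'$ is realizable. Let $P_\alpha$ be its minimal projectors, and let $r_\alpha$ be their ranks. After transposing the second factor, the projector onto the center becomes $\sum_\alpha P_\alpha\otimes P_\alpha/r_\alpha$. Contract the second factor with vectors $v,w$ such that $w^{\mathsf T}P_\alpha v=r_\alpha^2$. This realizes $\sum_\alpha r_\alpha P_\alpha$, and multiplying by it removes the weights. ∎

If the algebra is a factor, we instead gain access to a tensor factor of $L$.

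**Lemma 5.2.** *Let $L=A\otimes B$ be a port such that $\mathcal A=\operatorname{End}(A)\otimes I$ is realizable. Let $b\in B$ be a unit vector.*

1. *The space $A\otimes b$ is a port. If it carries a switch, then so does $L$.*
2. *If $\dim B\ge2$, then all operators of rank at most two on $A\otimes b$ are realizable.*
3. *The operator on $L\otimes L$ that exchanges the two copies of $A$ is realizable.*

*Proof.* Up to scalars, the projectors onto $\mathcal A$ and $\mathcal A'$ are $X\mapsto\operatorname{tr}_B(X)\otimes I$ and $X\mapsto I\otimes\operatorname{tr}_A(X)$. Applying the second to $vv^\dagger$ for a unit vector $v=a\otimes b$ gives $I\otimes bb^\dagger$. Applying the first to both factors of a switch tensor on $A\otimes b$ gives a switch on $L$.

For orthonormal $b_1,b_2$, put $v=x_1\otimes b_1+x_2\otimes b_2$ and $w=y_1\otimes b_1+y_2\otimes b_2$. Then $\operatorname{tr}_B(vw^\dagger)=x_1y_1^\dagger+x_2y_2^\dagger$, which proves the second item.

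Finally, permuting the legs of the projector onto $\mathcal A$ gives a multiple of $\sum_{s,t}(E_{st}\otimes I)\otimes(E_{ts}\otimes I)$, where the $E_{st}$ are matrix units. This is the exchange operator. ∎

In dimension two, every irreducible ternary tensor suffices.

**Lemma 5.3.** *Let $T$ be realizable, irreducible, and ternary, with supports $W_1,W_2,W_3$ of dimension two. Then some $W_i$ carries a switch.*

*Proof.* By Lemma 3.1, some slice $T(z_*)$ along the third leg has rank two. The operators $S(z)=T(z)T(z_*)^+$ on $W_1$ form a two-dimensional space that contains the identity.

**Case 1: This space contains a non-scalar diagonalizable operator.** Then $S(z)=\sum_{\alpha=1}^2(c_\alpha^{\mathsf T}z)P_\alpha$ for complementary rank-one idempotents $P_\alpha$ and independent vectors $c_\alpha$. The gadget $\operatorname{tr}(S(z)S(z'))$ realizes $C=\sum_\alpha c_\alpha c_\alpha^{\mathsf T}$, and $c_\alpha^{\mathsf T}C^+c_\beta=\delta_{\alpha\beta}$. Joining two copies of $S$ through $C^+$ realizes $\sum_\alpha P_\alpha\otimes P_\alpha$.

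**Case 2: Otherwise.** In a suitable orthonormal basis, $S(z)=z_0I+z_1E_{12}$ for independent linear forms $z_0,z_1$. The operators $I+tE_{12}$, their adjoints, and the scalars generate $\mathrm{GL}(W_1)$. In particular, $h=E_{12}+E_{21}$ is realizable. Since $S(z)h=z_0h+z_1E_{11}$, we obtain

$$\operatorname{tr}\bigl(S(x)h\,S(y)h\,S(z)h\bigr)=\tfrac12\sum_{\epsilon=\pm1}(x_1+\epsilon x_0)(y_1+\epsilon y_0)(z_1+\epsilon z_0).$$

All supports of this tensor equal $W_3$, and it falls under Case 1. ∎

## 6 Lower Bound for the Problem with Switches

We first record how to compute with couplings. Note that the conjugate of a switch is again a switch.

**Lemma 6.1.** *Let $P$ and $P'$ be switches.*

1. *Consider a network of realizable tensors with one slot for $P_\alpha$ and one for $P'_\beta$. Its values form a coupling.*
2. *All operators $\sum_\alpha d_\alpha P_\alpha$ are realizable.*
3. *Diagonal matrices are couplings of $P$ with itself. Transposes and products of couplings are couplings.*

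*Proof.* For the first item, plug one factor of each switch tensor into its slot. For the second, contract one factor of the switch tensor with vectors satisfying $w^{\mathsf T}P_\alpha v=d_\alpha$. This also gives diagonal couplings.

With $D=\sum_\alpha P_\alpha/\operatorname{rank}P_\alpha$, we have $\operatorname{tr}(P_\alpha P_\beta D)=\delta_{\alpha\beta}$. Joining two couplings through this pairing multiplies them. ∎

*Proof of Lemma 4.4.* Let $K$ be a coupling that witnesses wildness. After multiplication by diagonal matrices, it vanishes outside the witnessing submatrix, so we treat it as a $2\times2$ matrix. Write

$$K_1=K\operatorname{diag}(d_1,d_2)K^{\mathsf T}=\begin{pmatrix}a&b\\b&c\end{pmatrix}.$$

As $K$ has at most one zero, $a$ and $b$ are non-zero linear forms in $d_1,d_2$. We have $ac-b^2=d_1d_2(\det K)^2$. The polynomial $ac+b^2=2b^2+d_1d_2(\det K)^2$ is also non-zero, since $d_1d_2$ is not a multiple of a square. Choose $d_1,d_2$ so that these four quantities are non-zero. Then

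$$K_1\operatorname{diag}(b^2,-a^2)K_1=(b^2-ac)\begin{pmatrix}0&ab\\ab&b^2+ac\end{pmatrix}.$$

Diagonal scaling turns this into $H=\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)$, a coupling of a switch $P$ with itself.

Let $G$ be a graph without isolated vertices. Represent a vertex of degree $k$ by $\sum_\alpha P_\alpha^{\otimes k}$. This is $I_L$ for $k=1$, and a chain of $k-1$ switch tensors otherwise. Represent an edge by $\sum_{\alpha,\beta}H_{\alpha\beta}P_\alpha\otimes P_\beta$, and join vertices to edges through the pairing from Lemma 6.1.

The value of this network is the number of independent sets of $G$, which is #P-hard to compute [23]. The network uses a fixed finite set of realizable tensors, so Lemma 3.3 completes the proof. ∎

## 7 Tensors with a Switch

In Sections 7, 8, and 9.1, we assume that $\mathcal F$ is tame.

**Lemma 7.1.** *The members of every switch are orthogonal projectors. The patterns of couplings form a rectangular system.*

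*Proof.* For each $v$, the Gram matrix $\langle P_\beta v,P_\alpha v\rangle$ is a coupling. Take $v=v_\alpha+v_\beta$ with non-zero vectors from two different blocks. The corresponding submatrix is invertible and has a non-zero diagonal, so tameness gives $v_\alpha\perp v_\beta$.

A $2\times2$ matrix with exactly one zero is invertible, so all patterns are rectangular. For generic diagonal $D$, the pattern of $KDK'$ is the composition of the patterns of $K$ and $K'$. The other requirements follow from Lemma 6.1. ∎

In particular, $\bar P_\alpha=P_\alpha^{\mathsf T}$, so a switch and its conjugate have the same couplings. We call an equivalence relation *proper* if it has at least two classes.

**Lemma 7.2.** *If a rectangular system contains proper equivalence relations $\theta,\theta'$ on the same set, then $\theta\cup\theta'$ is a proper equivalence relation in the system.*

*Proof.* Suppose that $\alpha\,\theta\,\beta\,\theta'\,\gamma$, but $(\alpha,\gamma)\notin\theta\cup\theta'$. The relation $\theta\circ\mathrm{id}_{\{\alpha,\beta,\gamma\}}\circ\theta'$ contains $(\alpha,\alpha)$, $(\alpha,\gamma)$, and $(\gamma,\gamma)$. It does not contain $(\gamma,\alpha)$, which contradicts rectangularity.

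Hence $\theta\circ\theta'=\theta\cup\theta'$, and likewise $\theta'\circ\theta=\theta\cup\theta'$. So the union is transitive and lies in the system.

Suppose that the union has only one class, and pick $(\alpha,\beta)\notin\theta$. Then $\alpha\,\theta'\,\beta$. Every element is $\theta$-inequivalent to $\alpha$ or $\beta$, and thus $\theta'$-equivalent to both. So $\theta'$ is not proper, a contradiction. ∎

The next lemma says that a leg either separates two labels completely or does not distinguish them at all.

**Lemma 7.3.** *Let $P$ be a switch on $L$, and let $T$ be realizable with its first leg supported in $L$. Let $T_\alpha=P_\alpha T$, where $P_\alpha$ acts on the first leg. For every other leg $j$ and all $\alpha\neq\beta$ with $T_\alpha,T_\beta\ne0$, exactly one of the following holds.*

- *(a) The supports of $T_\alpha$ and $T_\beta$ on leg $j$ are orthogonal.*
- *(b) The tensors $T_\alpha$ and $T_\beta$ share the irreducible factor that contains leg $j$. This factor does not contain the first leg.*

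*If all $T_\alpha$ are non-zero, then equality together with (b) is an equivalence relation $\theta_j$ that is the pattern of a coupling.*

*Proof.* Contract all legs except $j$ with a tuple $u$ of vectors, and let $\varphi_\alpha(u)$ be the resulting slice of $T_\alpha$. The Gram matrix $\langle\varphi_\beta(u),\varphi_\alpha(u)\rangle$ is a coupling. By tameness, $\varphi_\alpha(u)$ and $\varphi_\beta(u)$ are orthogonal or linearly dependent. By (F2), one alternative holds for all $u$.

If it is the first, polarization gives (a). If it is the second, then

$$T_\alpha(x,u)\,T_\beta(x',u)=T_\alpha(x',u)\,T_\beta(x,u),$$

where $x$ and $x'$ are arguments for leg $j$. The irreducible factor of $T_\alpha(x,u)$ that involves $x$ must divide $T_\beta(x,u)$. It cannot contain the first leg, where the supports lie in different blocks. This gives (b).

The alternatives exclude each other. For generic $u$, the Gram matrix has pattern $\theta_j$. ∎

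**Lemma 7.4.** *Let $T$ be realizable and irreducible of arity at least three. Suppose that the support of some leg carries a switch. Then $T=\sum_c T_c$, and the support of every leg $j$ carries a switch $(P_c^j)$ with $P^j_cT=T_c$. Moreover, $\sum_cP^i_c\otimes P_c^j$ is realizable for all legs $i,j$.*

*Proof.* Let $P$ be a switch on the support of the first leg. All $T_\alpha=P_\alpha T$ are non-zero. Each $\theta_j$ is proper, since otherwise the $T_\alpha$ would share a factor and $T$ would be reducible. By Lemma 7.2, $\theta=\bigcup_j\theta_j$ is a proper equivalence relation and the pattern of a coupling $K$.

By tameness, $K$ has rank one on each class $c$ of $\theta$. Diagonal scaling makes all its non-zero entries equal to one. Hence the operators $P_c^1=\sum_{\alpha\in c}P_\alpha$ form a switch. Put $T_c=P^1_cT$. By Lemma 7.3, these tensors have orthogonal supports on every leg.

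For $j\neq1$, view tensors as matrices whose rows are indexed by leg $j$. Orthogonality on the first leg gives $T_cT_c^\dagger=T_cT^\dagger$. Therefore, the projector onto the support of $T_c$ on leg $j$ is

$$P_c^j=(P_c^1T)\,T^\dagger\,(TT^\dagger)^+.$$

This is a gadget with one slot for $P_c^1$. Applying such gadgets to the factors of $\sum_cP_c^1\otimes P_c^1$ proves the lemma. ∎

## 8 Tensors without a Switch

Let $J\colon L\to V^{\otimes n}$ be a realizable isometry on a port $L$. For $S\subseteq[n]$, define

$$\mathcal N_S=\{J^\dagger YJ\mid Y\text{ acts only on the legs in }S\},$$

and let $\mathcal A_S$ be the algebra generated by $\mathcal N_S$. Write $J=\sum_iM_i\otimes e_i$, where the $e_i$ form an orthonormal basis for the legs in $S^c$. Then $\mathcal N_{S^c}$ is spanned by the operators $M_j^\dagger M_i$.

The map $\Phi_S(X)=\sum_iM_iXM_i^\dagger$ is a gadget, and its adjoint has image $\mathcal N_S$. Thus $\mathcal N_S$ is realizable, and Lemma 5.1 applies to it. It is also the image of the realizable self-adjoint map

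$$\Psi_S(X)=\Phi_S^\dagger\Phi_S(X)=\sum_{i,j}(M_j^\dagger M_i)\,X\,(M_j^\dagger M_i)^\dagger.\tag{8.1}$$

A realizable injective map $M$ on $L$ is normalized to the realizable isometry $M(M^\dagger M)^{-1/2}$. We say that $S$ *receives* $M$ if $\mathcal N_{S^c}=\mathbb KI_L$ for this isometry. Equivalently, $M^\dagger YM\in\mathbb K\,M^\dagger M$ for all $Y$ acting on $S^c$.

**Lemma 8.1.** *The space $\mathcal N_S$ contains $\mathcal A_{S^c}'$ and is closed under multiplication by its elements on both sides.*

*Proof.* Let $E\in\mathcal A_{S^c}'$. If $\sum_iM_ix_i=0$, then $M_j^\dagger\sum_iM_iEx_i=E\sum_iM_j^\dagger M_ix_i=0$ for all $j$. Hence $\sum_iM_iEx_i=0$.

So there is an operator $\pi$ on the legs in $S$ with $\pi M_i=M_iE$ for all $i$, that is, $\pi J=JE$. It follows that $J^\dagger YJE=J^\dagger Y\pi J\in\mathcal N_S$ for every $Y$ acting on $S$. Taking $Y=I$ and taking adjoints give the remaining assertions. ∎

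### 8.1 Minimal Ports

An *atom* is a port that is inclusion-minimal among the ports of dimension at least two. The conjugate of an atom is an atom.

**Lemma 8.2.** *Let $W$ be an atom without a switch, and let $J$ be realizable and injective on $W$. For every $S$, one of $S$ and $S^c$ receives $J$.*

*Proof.* Normalize $J$, and let $d=\dim W$.

**Claim.** *No irreducible realizable tensor of arity at least three has all its legs supported in $W$ or $\overline W$.*

*Proof of Claim.* Otherwise, Lemma 3.1 gives such a tensor $T$ of arity three. By minimality, its supports equal $W$ or $\overline W$, and its binary slices have rank $0$, $1$, or $d$. If $d=2$, then Lemma 5.3 gives a switch on $W$.

So let $d\ge3$. The slices along the third leg form a $d$-dimensional space of $d\times d$ matrices. By Lemma 3.1, one of them is invertible. Choose bases in which it is the identity.

Every eigenspace of a slice has dimension at least $d-1$, so each slice has only one eigenvalue. Hence the traceless slices have rank at most one. By (F1), after possibly exchanging the first two legs,

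$$T(x,y,z)=z_0\,x^{\mathsf T}y+(x^{\mathsf T}v)\,(\ell(z)^{\mathsf T}y).$$

Here $v\neq0$, the map $\ell$ is linear of rank $d-1$, and the linear form $z_0$ is independent of the coordinates of $\ell$. For generic $y$, this gives a slice of rank exactly two, a contradiction. ◁

By the claim, $\Psi_S$ is a product of two binary tensors. Depending on how its legs are paired, $\Psi_S(X)$ equals $K\operatorname{tr}(K'X)$, $KXK'$, or $KX^{\mathsf T}K'$.

In the first case, $\mathcal N_S$ is one-dimensional, so $S^c$ receives $J$. In the other cases, $\Psi_S(vv^\dagger)$ has rank at most one for all $v\in W$. By (8.1), the space $\mathcal N_{S^c}v$ then has dimension at most one, and it contains $v$. Thus every member of $\mathcal N_{S^c}$ is scalar, and $S$ receives $J$. ∎

We next show that an atom cannot be hidden from every single leg.

**Lemma 8.3.** *If $J$ is a realizable isometry on an atom $W$, then $\mathcal N_{\{j\}}\ne\mathbb KI_W$ for some $j$.*

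*Proof.* First suppose that $W$ carries a switch and that all $\mathcal N_{\{j\}}$ are scalar. Then $\Phi_{\{j\}}(vv^\dagger)$ is the same for all unit vectors $v\in W$. So, for two labels $\alpha,\beta$, the tensors $JP_\alpha$ and $JP_\beta$ have equal supports on each output leg. By Lemma 7.3, they share the factors of all output legs. Hence they have the same image, which contradicts injectivity.

Now suppose that $W$ has no switch. We prove by induction on $n$ that a single leg receives $J$, which suffices by Lemma 8.1. The case $n=1$ is clear. By Lemma 8.2, either $\{n\}$ receives $J$, or $\mathcal N_{\{n\}}$ is scalar.

In the latter case, let $J_u$ arise by contracting leg $n$ with $u$. Then $J_u^\dagger J_u$ is scalar, so $J_u$ is zero or a multiple of an isometry. By induction, for each $u$ there is a $j<n$ such that $J_u^\dagger YJ_u$ is scalar for all $Y$ acting on $[n-1]\setminus\{j\}$.

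By (F2), one $j$ works for all $u$, and all operators $J_{u'}^\dagger YJ_u$ are scalar. They span $\mathcal N_{[n]\setminus\{j\}}$, so $\{j\}$ receives $J$. ∎

### 8.2 Splitting a Port

The following lemma is the main step.

**Lemma 8.4.** *Let $J$ be a realizable isometry on a port $L$ of dimension at least two. Then $\mathcal A_S$ and $\mathcal A_{S^c}$ are not both equal to $\operatorname{End}(L)$.*

*Proof.* Suppose that they are, and let $m=(\dim L)^2$. Products of $m$ elements of $\mathcal N_{S^c}$ span $\operatorname{End}(L)$. By (8.1), $\Psi_S^m(vv^\dagger)$ is therefore positive definite on $L$ for every non-zero $v\in L$. These realizable operators span the image of $\Psi_S^m$, which is $\mathcal N_S$.

Choose a basis $X_1,\dots,X_a$ of $\mathcal N_S$ among them. In the same way, choose a basis $Y_1,\dots,Y_b$ of $\mathcal N_{S^c}$. Using Lemma 3.4, let $g(z)$ be the product of $m$ copies of

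$$X_1(\cdot)\cdots X_a(\cdot)\,Y_1(\cdot)\cdots Y_b(\cdot),$$

with separate variables for each factor. Every factor can be set to $I_L$. The values of $g(z)$ include all words of length at most $m$ in the $X_i$. So they span $\operatorname{End}(L)$ even when all $Y$-factors are set to $I_L$. The same holds with $X$ and $Y$ exchanged.

Fix an atom $W\subseteq L$, and write $[X]=I_WXI_W$.

**Case 1: $W$ carries a switch.** Take unit vectors $v_1,v_2$ from different blocks. The matrix $K(z)=(\langle v_\beta,g(z)v_\alpha\rangle)_{\alpha,\beta}$ is a submatrix of a coupling. It is the identity when $g(z)=I_L$. Its entry $K_{12}$ is not identically zero, because the values of $g$ span $\operatorname{End}(L)$. For generic $z$, we thus have $K_{11}K_{12}\det K\ne0$, which contradicts tameness.

**Case 2: $W$ carries no switch.** By Lemma 8.2, each map $Jg(z)I_W$ is received by $S$ or by $S^c$. Both alternatives are systems of equations in $z,\bar z$. By (F2), one of them holds for all $z$. By symmetry, assume that

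$$[g^\dagger Ng]\in\mathbb K\,[g^\dagger g]\qquad\text{for all }N\in\mathcal N_S\text{ and all values }g\text{ of }g(z).\tag{8.2}$$

Set all $Y$-factors to $I_L$. We show by induction that $[h^\dagger h]$ is scalar for every product $h$ of the rightmost factors. This is clear for the empty product.

Let $X(\cdot)$ be the next factor to the left of $h$. For every integer $p\ge0$, the operator $X^{p/2}h$ is a value of $g(z)$. Taking $N=X$ in (8.2) gives

$$[h^\dagger X^{p+1}h]\in\mathbb K\,[h^\dagger X^ph].$$

Hence all $[h^\dagger X^ph]$ are scalar. Since $X(z)^\dagger X(z)$ is a polynomial in $X$, the induction step follows.

Thus $[g(z)^\dagger g(z)]$ is scalar throughout this subfamily. Polarize and set $g(z')=I_L$. Then $[g(z)]$ is always scalar, so $[X]$ is scalar for every $X\in\operatorname{End}(L)$. This contradicts $\dim W\ge2$. ∎

**Lemma 8.5.** *Let $J\colon L\to V^{\otimes n}$ be a realizable isometry on a port without a switch. Then $\mathcal A_{S^c}=\mathcal A_S'$ for all $S$. Moreover, $L=A_1\otimes\dots\otimes A_n$, where $\mathcal A_{\{j\}}$ consists of all operators on the factor $A_j$.*

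*Proof.* All $\mathcal A_S$ are factors by Lemma 5.1. We prove the first assertion by induction on $\dim L$, where dimension one is trivial. By Lemma 8.4 and symmetry, we may assume that $\mathcal A_S=\operatorname{End}(A)\otimes I$ for $L=A\otimes B$ with $\dim B\ge2$.

By Lemma 8.1, $\mathcal N_{S^c}$ is closed under multiplication by $I\otimes\operatorname{End}(B)$ on both sides. Hence $\mathcal N_{S^c}=\mathcal N_0\otimes\operatorname{End}(B)$ for some $\mathcal N_0\subseteq\operatorname{End}(A)$.

Restrict $J$ to $A\otimes b$, which is a smaller port without a switch by Lemma 5.2. For this restriction, the algebra of $S$ is $\operatorname{End}(A)$, and the space of $S^c$ is $\mathcal N_0$. By induction they commute, so $\mathcal N_0$ is scalar. This proves the first assertion.

In particular, the $\mathcal A_{\{j\}}$ are commuting factors. So $L=A_1\otimes\dots\otimes A_n\otimes B$ for some space $B$. Choose unit vectors $a_j\in A_j$. By Lemma 5.2, applied to the commutants, the projectors $a_ja_j^\dagger\otimes I$ are realizable. Hence $a_1\otimes\dots\otimes a_n\otimes B$ is a port.

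The restriction of $J$ to this port has only scalar spaces $\mathcal N_{\{j\}}$. By Lemma 8.3, the port contains no atom, so $\dim B=1$. ∎

### 8.3 Wires

A port of dimension at least two is *free* if all operators of rank at most two on it are realizable. A port is *wired* if it has a realizable isomorphism onto a tensor product of free ports. Both notions are preserved by conjugation.

**Lemma 8.6.** *Let $T$ be realizable and irreducible of arity at least three. If the support of a leg carries no switch, then it is wired.*

*Proof.* Let $L$ be the conjugate of this support. Then $T$ is an injective map on $L$ with at least two output legs. Normalize it to an isometry $J$, and apply Lemma 8.5.

Suppose that at least two $A_j$ have dimension at least two. Fix a unit vector $a=a_1\otimes\dots\otimes a_n$. For each such $A_j$, let $L_j\subseteq L$ arise from $a$ by replacing $a_j$ with $A_j$. By Lemma 5.2, $L_j$ is a free port.

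Given a vector in $L$, append one copy of $a$ for each $L_j$. Exchange the factor $A_j$ of the input with that of the corresponding copy, again using Lemma 5.2. The input position now holds $a$ and can be contracted away. This realizes an isomorphism from $L$ onto $\bigotimes_jL_j$.

Otherwise, $L=A_j$ for one $j$, and $\mathcal N_{[n]\setminus\{j\}}$ is scalar. In the expansion $J=\sum_iM_i\otimes e_i$ for $S=\{j\}$, all $M_i^\dagger M_k$ are then scalar. A unitary change of the basis $(e_i)$ gives

$$J=\sum_{i=1}^r\sqrt{p_i}\;U_i\otimes e_i,$$

where $p_i>0$ and the $U_i$ are isometries with orthogonal images. Irreducibility gives $r\ge2$. For $v=U_1x_1+U_2x_2$ and $w=U_1y_1+U_2y_2$, we have

$$J^\dagger(vw^\dagger\otimes I)J=p_1x_1y_1^\dagger+p_2x_2y_2^\dagger.$$

So $L$ itself is free. ∎

**Lemma 8.7.** *Let $T$ be realizable and non-zero.*

1. *If all legs are supported in free ports, then all irreducible factors of $T$ have arity at most two.*
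2. *Suppose that the first leg is supported in a port with a switch $P$, and all other legs are supported in free ports. If $P_\alpha T\neq0$ for at least two labels, then the first leg has a one-dimensional support.*

*Proof.* Suppose that the first item fails. Lemma 3.1 gives an irreducible ternary tensor on free ports. Choose two independent slices along its first leg, one of rank at least two. An operator of rank two on that leg keeps exactly the span of these slices. The result has supports of dimensions $2$, at least $2$, and at least $2$, so it is irreducible.

Repeat this for the other two legs. Lemma 5.3 then gives a switch on a two-dimensional subspace of a free port. All operators on that subspace are realizable, so every $2\times2$ matrix is a coupling. This contradicts tameness.

For the second item, suppose that two non-zero tensors $P_\alpha T$ and $P_\beta T$ have orthogonal supports on a leg $j\neq1$. Contract the other legs so that both yield non-zero vectors. An operator of rank two on leg $j$ makes these vectors independent and non-orthogonal. The resulting tensor violates Lemma 7.3.

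So alternative (b) holds for every $j\ne1$. Hence $P_\alpha T=v_\alpha\otimes T'$ for a common tensor $T'$, and $T=(\sum_\alpha v_\alpha)\otimes T'$. ∎

*Proof of Lemma 4.7.* We use induction on the dimension of the common support of the legs of $T\ne0$. The partition of the legs into irreducible factors is invariant under all permutations. So $T$ is irreducible or has the form $v^{\otimes n}$.

Assume that $T$ is irreducible. If its support has no switch, apply Lemma 8.5 to the normalized map given by one leg. By symmetry, all algebras $\mathcal A_{\{j\}}$ are equal. There are at least two, and they commute. Hence every $A_j$ is one-dimensional, which contradicts irreducibility.

Thus Lemma 7.4 applies. Start from $P_c^1T=P_c^3T$ and exchange the first two legs. This shows that $P^1_c$ and $P^2_c$ have the same effect on the second leg, so they are equal. The same argument works for any two legs.

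Therefore, each $T_c$ is symmetric. These tensors are realizable by Lemma 6.1, and they have smaller, pairwise orthogonal supports. The induction hypothesis finishes the proof. ∎

## 9 Constructing and Evaluating Layouts

### 9.1 Proof of Lemma 4.5: Constructing a Layout

Factor the non-zero members of $\mathcal F$ into irreducible tensors. Put the binary factors and their transposes into $\mathcal B$. Each factor of arity at least three becomes a node.

If the support of one of its legs carries a switch, make the node switching by Lemma 7.4. Its proper partial sums are realizable by Lemma 6.1, and we treat them recursively. Their supports are smaller, so the construction is finite.

Otherwise, all supports are wired by Lemma 8.6, and we take the free ports as wires. A leg has at most two wires. Indeed, with three or more, a suitable vector on that leg would split into a tensor with an irreducible ternary factor, contradicting Lemma 8.7. By the same lemma, the node is a product of tensors with at most two wires each.

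As the rectangular system, take the patterns of all couplings between the switches of the nodes. By the last assertion of Lemma 7.4, it does not matter which leg of a node we use.

Every link is realizable. Splitting its wired legs into wires and applying Lemma 8.7 gives (L1) and (L2).

For (L3), let $E$ be a link between switches $P$ and $P'$. For all $v,w$, the matrix with entries $(P_\alpha v)^{\mathsf T}E(P'_\beta w)$ is a coupling. For generic $v,w$, its pattern $R$ consists of exactly the pairs of blocks on which $E$ is non-zero.

Consider a component of $R$ with at least two labels on each side. Choose generic bases of its blocks, so that all entries of $E$ on the component are non-zero. A $2\times2$ submatrix whose rows lie in different blocks and whose columns lie in different blocks is a submatrix of a coupling. It is therefore singular.

Since there are at least two column blocks, rows from different blocks are proportional. Since there are at least two row blocks, all rows are proportional. This proves (L3). ∎

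### 9.2 Proof of Lemma 4.6: Evaluating a Network

**Simplification.** We maintain a scalar and a network of nodes. Each leg is attached to a vector or joined to another leg by a link. Apply the following rules exhaustively, giving priority to earlier rules.

1. Replace each covered tensor by its factors. Multiply factors of arity at most two into the adjacent links, vectors, or scalar.
2. If a link has rank zero, return zero. If it has rank one, cut it into two vectors.
3. If a link vanishes on a block of a switching node, delete the corresponding term from that node.

The rules preserve the value and never enlarge a support. The second removes a link, and the third shrinks a support. So there are polynomially many steps.

We then evaluate each connected component separately. By (L2) and Rules 2 and 3, no link joins a switching node to a wired node.

**Components of wired nodes.** Split every leg into its wires. Each node, link, and vector becomes a product of tensors with at most two wires. We find these factorizations by inspecting tensors of constant size. The component becomes a union of paths and cycles, which we evaluate by matrix multiplication.

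**Components of switching nodes.** Choose a rooted spanning tree. For each tree link, find a relation $R$ as in (L3). By Rule 3, every label at either end occurs in $R$. By Rule 2, $R$ is not a single product, so it has at least two components.

The *label graph* has a vertex $(x,\alpha)$ for every node $x$ and label $\alpha\in\Lambda_x$. Its edges are given by these relations.

**Claim.** *The label graph is disconnected.*

*Proof of Claim.* Let $\theta_x$ be connectivity on $\Lambda_x$ within the label graph of the subtree at $x$. We show that $\theta_x$ is a proper equivalence relation in the rectangular system. At a leaf, it is equality.

Let $y$ be a child of $x$, with relation $R\subseteq\Lambda_x\times\Lambda_y$. Then $\pi=R^{-1}\circ R$ is a proper equivalence relation on $\Lambda_y$. By induction and Lemma 7.2, so is $\theta_y\cup\pi$.

The relation $R\circ(\theta_y\cup\pi)\circ R^{-1}$ is an equivalence relation on $\Lambda_x$ with the same number of classes. It describes connectivity through the subtree of $y$. Applying Lemma 7.2 to these relations for all children proves the assertion for $x$. ◁

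Every label has a neighbor across each incident tree link. Thus every connected component $C$ of the label graph contains a label of every node. There are at most $q$ such components, and each contains a proper subset of the labels of each node.

Expand all nodes as sums. In a non-zero term, the chosen labels are adjacent across all tree links, so they lie in one component $C$. The value is therefore a sum of at most $q$ network values, one for each $C$. In each of these networks, every node is replaced by a proper partial sum. We evaluate them recursively.

**Running time.** Branching decreases the dimension of the support of every leg. Hence the recursion has depth at most $q$, and each level multiplies the total number of legs by at most $q$.

Every link is a product of linearly many matrices from $\mathcal B$. Every vector is such a product applied to an input vector, a fixed vector, or a vector obtained by cutting a link. Vectors are never used to form new links. Cutting a link or factoring a tensor into wires requires only a constant number of arithmetic operations on its entries.

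All numbers therefore lie in a fixed number field and have polynomial bit length. The algorithm runs in polynomial time. ∎
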